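\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Mod}{\mathrm{Mod}(S)}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\CAT}{\mathrm{CAT}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
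\numberwithin{equation}{section}

\title[Bowditch representations and the Hopf decomposition]{Bowditch representations of closed surface groups and the Hopf decomposition of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Hopf decomposition of the action of the mapping class group of a closed surface on its character variety in any adjoint semisimple Lie group: almost every representation either has a proper energy functional on Teichm\"uller space or is recurrent. For actions on $\CAT(-1)$ spaces, we show that properness of the energy is equivalent to Bowditch's conditions on simple closed curves and to simple-stability. It follows that for every group of rank one, the action is conservative outside the set of Bowditch representations, and that this set has finite covolume and contains every domain of discontinuity up to a null set. Finally, we show that recurrence cannot be improved to ergodicity for $\PU(2,1)$.
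\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$, with fundamental group $\Gamma$, and let $G$ be a connected semisimple Lie group with trivial center and symmetric space $\X$. We call a representation $\rho:\Gamma\to G$ \emph{irreducible} if it fixes no point of $\partial \X$ and has trivial centralizer. Zariski dense representations are irreducible. The conjugacy classes of irreducible representations form a manifold $\chi(\Gamma,G)$, the smooth part of the character variety. The mapping class group $\Mod$ acts on it by $\Phi.\rho=\rho\circ\Phi^{-1}$ and preserves the volume $\mu$ of the Atiyah--Bott--Goldman symplectic form \cite{Gol84}.

When $G$ is not compact, this action displays two opposite behaviors. It has domains of discontinuity, such as the set of convex-cocompact representations when $G$ has rank one, and it is expected to be chaotic elsewhere. For $\PSL(2,\R)$ and $\PSL(2,\C)$, Goldman \cite{Gol06} conjectured that the action is ergodic, component by component, outside the convex-cocompact set. For $\PSL(2,\R)$, March\'e--Wolff \cite{MW16} treated genus two, and Lin \cite{Lin} and Wan \cite{Wan} recently treated the Euler numbers $|e|\leq g-1$. For $\PSL(2,\C)$, the quasi-Fuchsian set is a maximal \emph{connected} domain of discontinuity \cite{SS,CS}. For several other groups, the convex-cocompact or Anosov set lies in a strictly larger domain \cite{TW,RA,MW26}. We refer to \cite{CMS} for a survey.

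The question behind these works is where the discontinuous behavior ends. We answer it, up to a set of measure zero, for all groups $G$. The answer is given in terms of the energy functional on the Teichm\"uller space $\T$ of $S$.

\begin{Definition}[see Goldman--Wentworth \cite{GW}, Labourie \cite{Lab}]\label{def:energy}
The \emph{energy} of $\rho$ at $\Sigma\in\T$ is
\[
E(\Sigma,\rho)=\inf_f\int_\Sigma |df|^2\,dA,
\]
where $f:\widetilde S\to\X$ ranges over the $\rho$-equivariant Lipschitz maps. We say that $\rho$ has \emph{proper energy} if the sets $\T_\rho(T)=\{\Sigma\in\T \mid E(\Sigma,\rho)\leq T\}$ are all compact. We write $\PP(\Gamma,G)\subset\chi(\Gamma,G)$ for the set of representations with proper energy.
\end{Definition}

\subsection{Dynamics of the mapping class group}
The action on an invariant Borel set $Y$ is \emph{dissipative} if the stabilizers are finite and some Borel subset of $Y$ meets each orbit in $Y$ exactly once. It is \emph{conservative} if Poincar\'e recurrence holds: for every Borel set $W\subset Y$ and almost every $\rho\in W$, infinitely many mapping classes send $\rho$ into $W$. The partition into a dissipative and a conservative part is unique up to null sets and is called the \emph{Hopf decomposition}. A point $\rho$ is \emph{recurrent} if $\Phi_n.\rho\to\rho$ for some sequence of distinct mapping classes.

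\begin{Theorem}\label{thm:hopf}
Let $G$ be a connected semisimple Lie group with trivial center. The action of $\Mod$ is dissipative on $\PP(\Gamma,G)$ and conservative on its complement in $\chi(\Gamma,G)$. In particular, almost every $\rho\in\chi(\Gamma,G)$ satisfies exactly one of the following:
\begin{enumerate}[label=(\alph*)]
\item $\rho$ has proper energy, and $\Phi.\rho$ leaves every compact set as $\Phi\to\infty$;
\item $\rho$ is recurrent.
\end{enumerate}
\end{Theorem}

Goldman--Wentworth \cite{GW} proved that convex-cocompact representations have proper energy, and used this to show that $\Mod$ acts properly on them. Labourie \cite{Lab} proved both properties for Hitchin and maximal symplectic representations. Theorem \ref{thm:hopf} yields a converse, which needs no geometric assumption on the representations.

\begin{Corollary}\label{cor:domain}
In any domain of discontinuity for $\Mod$ in $\chi(\Gamma,G)$, almost every representation has proper energy, and hence admits an equivariant branched minimal immersion $\widetilde S\to\X$.
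\end{Corollary}

\subsection{Characterizations of Bowditch representations}
Bowditch \cite{Bow} and Tan--Wong--Zhang \cite{TWZ08} constructed a domain of discontinuity for representations $\F_2\to\mathrm{SL}(2,\C)$ by imposing conditions on primitive elements, that is, on the non-peripheral simple closed curves of a one-holed torus. Schlich \cite{Sch} extended their theory to actions of $\F_2$ on Gromov-hyperbolic spaces. She showed that these conditions amount to linear growth of lengths and to Minsky's primitive-stability \cite{Min}; see \cite{Sch4} for the four-punctured sphere. We prove a closed surface analogue, which makes the set $\PP(\Gamma,G)$ explicit in rank one.

Let $\X$ now be a complete $\CAT(-1)$ space. Definition \ref{def:energy} still makes sense, with $|df|$ the pointwise Lipschitz constant. A \emph{simple curve} is the free homotopy class of an essential simple closed curve. Fix a hyperbolic metric $h_0$ on $S$, with distance $d_0$ on $\widetilde S$. We write $\Vert\gamma\Vert$ for the $h_0$-length of $\gamma$ and $l_\rho(\gamma)$ for the translation length of $\rho(\gamma)$. Given a $\rho$-equivariant Lipschitz map $f_0:\widetilde S\to\X$, the representation $\rho$ is \emph{simple-stable} if there exist $C,D>0$ such that
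\[
d(f_0(y),f_0(y'))\geq \tfrac1C\, d_0(y,y')-D
\]
whenever $y$ and $y'$ lie on the same lift of a simple closed geodesic. This does not depend on $f_0$.

\begin{Theorem}\label{thm:equivalence}
Let $\X$ be a complete $\CAT(-1)$ space. For $\rho:\Gamma\to\Isom(\X)$, the following are equivalent:
\begin{enumerate}[label=(BQ\alph*)]
\item\label{BQa} every simple curve has hyperbolic image, and for each $K$ only finitely many simple curves satisfy $l_\rho(\gamma)\leq K$;
\item\label{BQb} there exists $C>0$ such that $l_\rho(\gamma)\geq\frac1C\Vert\gamma\Vert$ for every simple curve $\gamma$;
\item\label{BQc} $\rho$ is simple-stable;
\item\label{BQd} $\rho$ has proper energy.
\end{enumerate}
\end{Theorem}

We call such a $\rho$ a \emph{Bowditch representation}. Together, the two theorems give the following picture.

\begin{Theorem}\label{thm:rankone}
Assume that $G$ is simple of real rank one, and let $\mathrm{BQ}(\Gamma,G)\subset\chi(\Gamma,G)$ be the set of Bowditch representations.
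\begin{enumerate}[label=(\alph*)]
\item The action of $\Mod$ on the complement of $\mathrm{BQ}(\Gamma,G)$ is conservative.
\item The set $\mathrm{BQ}(\Gamma,G)$ is a domain of discontinuity, and contains every other one up to a null set.
\item The quotient $\mathrm{BQ}(\Gamma,G)/\Mod$ has finite volume.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor:nonliftable}
The action of $\Mod$ is conservative on the whole set of irreducible representations $\Gamma\to\PSL(2,\C)$ that do not lift to $\mathrm{SL}(2,\C)$.
\end{Corollary}

\begin{Remark}
\begin{enumerate}[label=\arabic*.]
\item Theorem \ref{thm:rankone} applies to real, complex and quaternionic hyperbolic spaces and to the Cayley plane. That simple-stable representations form a domain of discontinuity follows from an argument of Minsky \cite{Min}; see also \cite{TW,MW26}. What is new is the description of the complement and the finiteness of the covolume.
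\item Minsky--Wang \cite{MW26} for $\HH^n$ with $n\geq4$, and Remfort-Aurat \cite{RA} for $\PU(2,1)$, used simple-stability to enlarge the convex-cocompact domain. By Theorem \ref{thm:rankone}, any further enlargement has measure zero.
\item An ergodic action on a space without atoms is conservative, so (a) is the recurrence statement contained in conjectures of Goldman's type. We do not prove ergodicity for $\PSL(2,\C)$. Nor do we answer Minsky's question \cite{Min} of whether simple-stable representations into $\PSL(2,\C)$ are quasi-Fuchsian.
\item In higher rank, we do not know whether $\PP(\Gamma,G)$ agrees with an open set up to measure zero.
\end{enumerate}
\end{Remark}

\subsection{Failure of ergodicity}
In the generality of Theorem \ref{thm:rankone}, conservativity cannot be replaced by ergodicity, even within one component.

\begin{Theorem}\label{thm:nonergodic}
Let $g\geq4$. The complement of $\mathrm{BQ}(\Gamma,\PU(2,1))$ contains a non-empty invariant open set in which every representation sends exactly one simple curve to a non-hyperbolic isometry. The action on this open set has no ergodic component of positive measure.
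\end{Theorem}

\subsection{An ingredient of the proof}
There are two obstacles to proving recurrence. The measure $\mu$ is infinite in general. Moreover, the energy of $\rho$ may stay bounded only along surfaces that degenerate in moduli space, and such surfaces do not produce any bounded subsequence in the orbit of $\rho$. Both obstacles are removed by the following statement, which holds however degenerate $\Sigma$ is.

\begin{Proposition}\label{prop:distribution}
For every $T\geq0$, the volume $V(T)=\mu\{\rho\in\chi(\Gamma,G)\mid E(\Sigma,\rho)\leq T\}$ is finite and does not depend on $\Sigma\in\T$.
\end{Proposition}

The proof uses Hitchin's circle action on Higgs bundles \cite{Hit87}. It preserves the volume and the energy, and it acts with weight two on the Hopf differential, which is the derivative of the energy along $\T$. These properties are classical, and they are also central in \cite{Hit26}. Given the proposition, we integrate over moduli space against the volume of McMullen's metric \cite{McM}, which is finite and gives a definite mass to every unit ball of $\T$. For $\PSL(2,\R)$, the Goldman measure is transferred to moduli space in a different way in \cite{Wan}.

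\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the classical results that we use. Proposition \ref{prop:distribution} is proved in Section \ref{sec:distribution}, and Theorem \ref{thm:hopf} and Corollary \ref{cor:domain} in Section \ref{sec:hopf}. Section \ref{sec:bowditch}, which is independent of these two, contains the proof of Theorem \ref{thm:equivalence}. In Section \ref{sec:rankone} we prove Theorem \ref{thm:rankone}, Corollary \ref{cor:nonliftable} and Theorem \ref{thm:nonergodic}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Teichm\"uller space}
We endow $\T$ with the Teichm\"uller distance $d_\T$, for which closed balls are compact. Precomposing with a $K$-quasiconformal map multiplies the energy of a map by at most $K$. Hence, for $\Sigma,\Sigma'\in\T$ and $\Phi\in\Mod$,
\begin{equation}\label{eq:energy}
E(\Sigma',\rho)\leq e^{2d_\T(\Sigma,\Sigma')}E(\Sigma,\rho),\qquad E(\Phi.\Sigma,\Phi.\rho)=E(\Sigma,\rho).
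\end{equation}
In particular $\T_\rho(T)$ is closed, so it is compact as soon as it is bounded.

McMullen \cite{McM} constructed a $\Mod$-invariant Riemannian metric on $\T$ that is comparable to the Teichm\"uller metric and has finite covolume. Its curvature is bounded and its injectivity radius on $\T$ is bounded below. We only need the following consequence for its volume $\nu$.

\begin{Theorem}[McMullen \cite{McM}]\label{thm:mcmullen}
There exist a $\Mod$-invariant measure $\nu$ on $\T$, a Borel set $\mathcal D\subset\T$ meeting every orbit, and a constant $v_0>0$, such that $\nu(\mathcal D)<\infty$ and every open $d_\T$-ball of radius $1$ has measure at least $v_0$.
\end{Theorem}

\subsection{The symplectic form and harmonic maps}\label{subsec:harmonic}
Write $\X=G/K$, let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, and let $B$ be the Killing form. We give $\X$ the metric defined by a positive multiple of $B$, and $|df|$ denotes the Hilbert--Schmidt norm. Using the pointwise Lipschitz constant instead changes the energy by a factor of at most $2$, so it does not affect properness.

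The irreducible representations form a smooth open subset of $\Hom(\Gamma,G)$ on which $G$ acts freely and properly. Its tangent space at $\rho$ is the space of cocycles $Z^1(\Gamma,\mathfrak g)$. We use two expressions for the symplectic form \cite{Gol84}. If $\sum_j n_j(\alpha_j,\beta_j)$ is a cycle of the bar complex representing $[S]$, then on cocycles
\begin{equation}\label{eq:cup}
\omega(u,v)=\sum_j n_j\,B\big(u(\alpha_j),\Ad\rho(\alpha_j)\,v(\beta_j)\big).
\end{equation}
On variations $\dot D_1,\dot D_2$ of a flat connection, $\omega(\dot D_1,\dot D_2)=\int_S B(\dot D_1\wedge\dot D_2)$.

For $\rho$ irreducible and $\Sigma\in\T$, there is a unique $\rho$-equivariant harmonic map, and its energy is $E(\Sigma,\rho)$ \cite{Cor,Don}. It depends smoothly on $\rho$ and on the metric of $S$ \cite{Sle}.

A smooth equivariant map $f$ is the same as a reduction $Q$ of the flat $G$-bundle to $K$. The flat connection then splits as $D=A+\Psi$. Here $A$ is a connection on $Q$, and $\Psi$ is a $1$-form with values in $\mathfrak p_Q=Q\times_K\mathfrak p$, which is identified with $df$. The connection $D$ is flat and $f$ is harmonic if and only if
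\begin{equation}\label{eq:hitchin}
F_A+\tfrac12[\Psi\wedge\Psi]=0,\qquad d_A\Psi=0,\qquad d_A{*\Psi}=0,
\end{equation}
where $*$ is the Hodge star of $\Sigma$.

\subsection{$\CAT(-1)$ spaces}
Let $\X$ be a complete $\CAT(-1)$ space. For an isometry $a$, the translation length $l(a)=\inf_x d(x,ax)$ equals $\lim \frac1n d(x,a^nx)$. Besides the Morse lemma and the local-to-global principle for quasi-geodesics, we use the following standard facts (see \cite{BH,DSU}, and \cite{Res} for the last one).
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $l(a)>0$, that is, if $a$ is hyperbolic, then $a$ has an axis. For each $R$, the set $\{x\mid d(x,ax)\leq R\}$ lies within bounded distance of it.
\item\label{F2} If $l(a)=0$, there is a $1$-Lipschitz path $c:[0,\infty)\to\X$ with $d(c(t),ac(t))\leq Ce^{-t}$ for some $C$. It is a constant path or a ray toward the parabolic fixed point.
\item\label{F3} On the stabilizer of a point of $\partial\X$, the function $l$ is the absolute value of a homomorphism to $\R$.
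\item\label{F4} Gromov products satisfy $(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\log2$.
\item\label{F5} For every geodesic triangle in $\X$, there is a $1$-Lipschitz map from the solid comparison triangle in $\HH^2$ to $\X$ which sends each side isometrically onto the corresponding side.
\end{enumerate}

\section{The distribution of the energy}\label{sec:distribution}

This section is devoted to Proposition \ref{prop:distribution}. We abbreviate $\chi=\chi(\Gamma,G)$.

\subsection{Finiteness}
The sublevel sets of the energy are not compact in $\chi$, because they accumulate on reducible representations. We control their volume by a semialgebraic argument.

\begin{Lemma}\label{lem:finite}
For all $\Sigma$ and $T$, the set $\{\rho\in\chi\mid E(\Sigma,\rho)\leq T\}$ has finite volume.
\end{Lemma}

\begin{proof}
Write $\Sigma=\Gamma\backslash\HH^2$, and fix generators $s_1,\dots,s_{2g}$ of $\Gamma$ and a disc $\Delta\subset\HH^2$. Let $(s_i^t)_{t\in\R}$ be the one-parameter group of isometries of $\HH^2$ with $s_i^1=s_i$. For a smooth $\rho$-equivariant map $f$, integrate $|df|$ along the paths $t\mapsto s_i^ty$, $t\in[0,1]$, and then over $y\in\Delta$. This gives
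\[
\int_\Delta\sum_i d\big(f(y),\rho(s_i)f(y)\big)\,dA\leq C\int_\Sigma|df|\,dA\leq C'\Big(\int_\Sigma|df|^2\,dA\Big)^{1/2},
\]
with $C,C'$ independent of $f$ and $\rho$. So if $E(\Sigma,\rho)\leq T$, some point of $\X$ is moved a bounded distance by all the $\rho(s_i)$. View $G$ as a closed semialgebraic subgroup of $\mathrm{GL}(\mathfrak g)$. Then $\rho$ is conjugate into the compact semialgebraic set
\[
\mathcal C=\{\rho\in\Hom(\Gamma,G)\mid \Vert\Ad\rho(s_i)^{\pm1}\Vert\leq R\text{ for all }i\},
\]
for some $R$ depending only on $\Sigma$ and $T$.

Irreducibility is a semialgebraic condition, since $G$ has finitely many conjugacy classes of parabolic subgroups. Conjugacy is a semialgebraic equivalence relation. By definable choice \cite[Chapter 6]{vdD}, there is a semialgebraic set $Z\subset\mathcal C$ consisting of exactly one point from each irreducible conjugacy class that meets $\mathcal C$. It is a finite union of smooth manifolds which inject into $\chi$, so $\dim Z\leq 2m:=\dim\chi$. Being bounded and semialgebraic, $Z$ has finite $2m$-dimensional Hausdorff measure, by the Cauchy--Crofton formula. By \eqref{eq:cup}, the pull-back of $\omega$ is bounded over $\mathcal C$ with respect to the ambient Euclidean metric. Hence $\int_Z|\omega^m|<\infty$.
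\end{proof}

\subsection{The quarter turn}
We only need one element of Hitchin's circle action, namely $\Psi\mapsto*\Psi$. We check its properties directly, since $G$ is an arbitrary real group.

\begin{Lemma}\label{lem:irreducible}
Let $(A,\Psi)$ solve \eqref{eq:hitchin}. The holonomy $\rho$ of $A+\Psi$ is irreducible if and only if both of the following hold:
\begin{enumerate}[label=(\roman*)]
\item every gauge transformation of $Q$ fixing $A$ and $\Psi$ is trivial;
\item every section $s$ of $\mathfrak p_Q$ with $d_As=0$ and $[\Psi,s]=0$ is zero.
\end{enumerate}
\end{Lemma}

\begin{proof}
The objects in (i) and (ii) are parallel for $A+\Psi$. They therefore define elements of the centralizer of $\rho$ or of its Lie algebra, and are trivial if $\rho$ is irreducible.

Conversely, assume (i) and (ii), and let $f$ be the harmonic map. Suppose that $\rho$ fixes a point of $\partial\X$, with Busemann function $b$. The form $d(b\circ f)$ descends to $S$, so the non-negative function $\Delta(b\circ f)=\mathrm{tr}\,\mathrm{Hess}\,b(df,df)$ has integral zero on $S$. Thus $df$ takes values in the kernel of $\mathrm{Hess}\,b$, which is the centralizer of $\nabla b$ in $\mathfrak p$. The unit section $s=\nabla b\circ f$ then contradicts (ii).

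Now let $z\in G$ centralize $\rho$. The map $zf$ is equivariant and harmonic, so the energy, which is convex along the geodesic homotopy from $f$ to $zf$, is constant along it. By the second variation formula, the initial velocity $s$ of this homotopy satisfies $d_As=0$ and $[\Psi,s]=0$. Hence $zf=f$ by (ii). Then $z$ defines a gauge transformation of $Q$ fixing $A$ and $\Psi$, and $z=1$ by (i).
\end{proof}

\begin{Lemma}\label{lem:turn}
For each $\Sigma\in\T$, there is a volume-preserving diffeomorphism $R_\Sigma$ of $\chi$ such that, for all $\rho\in\chi$,
\[
E(\Sigma,R_\Sigma\rho)=E(\Sigma,\rho)\qquad\text{and}\qquad d_\Sigma E(\cdot,R_\Sigma\rho)=-\,d_\Sigma E(\cdot,\rho).
\]
Here $d_\Sigma$ is the differential at the point $\Sigma$ of a function on $\T$.
\end{Lemma}

\begin{proof}
Let $(A,\Psi)$ be the solution of \eqref{eq:hitchin} attached to $\rho$. Since $[*\Psi\wedge*\Psi]=[\Psi\wedge\Psi]$ and $**\Psi=-\Psi$, the pair $(A,*\Psi)$ is also a solution. Let $R_\Sigma\rho$ be the holonomy of $A+*\Psi$. The conditions of Lemma \ref{lem:irreducible} are the same for $\Psi$ and $*\Psi$, so $R_\Sigma\rho$ is irreducible. The map $R_\Sigma$ is smooth because harmonic maps depend smoothly on $\rho$. By uniqueness of harmonic maps, $R_\Sigma^4$ is the identity, so $R_\Sigma$ is a diffeomorphism. It preserves $E(\Sigma,\rho)=\int|\Psi|^2\,dA$.

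Since $\mathfrak k$ and $\mathfrak p$ are $B$-orthogonal, on two variations of a solution we have
\[
\omega\big((\dot A_1,\dot\Psi_1),(\dot A_2,\dot\Psi_2)\big)=\int_SB(\dot A_1\wedge\dot A_2)+\int_SB(\dot\Psi_1\wedge\dot\Psi_2).
\]
This is unchanged when each $\dot\Psi_i$ is replaced by $*\dot\Psi_i$. So $R_\Sigma$ preserves $\omega$ and $\mu$.

Finally, let $h_t$ be a smooth path of metrics whose value $h$ at $t=0$ represents $\Sigma$. The harmonic map is a critical point of the energy, so its variation does not contribute to the derivative, and
\begin{equation}\label{eq:variation}
\frac{d}{dt}\Big|_{t=0}E(h_t,\rho)=-\int_S\big\langle\dot h,\ \langle\Psi,\Psi\rangle-\tfrac12|\Psi|^2h\big\rangle\,dA .
\end{equation}
Here $\langle\Psi,\Psi\rangle$ is the pull-back of the metric of $\X$. Replacing $\Psi$ by $*\Psi$ precomposes this symmetric tensor with a rotation by $\pi/2$, which changes the sign of its trace-free part.
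\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:distribution}]
Finiteness is Lemma \ref{lem:finite}. Let $F:\R\to\R$ be smooth with compact support, let $(\Sigma_t)_{t\in[0,1]}$ be a smooth path in $\T$, and set
\[
I(t)=\int_\chi F\big(E(\Sigma_t,\rho)\big)\,d\mu(\rho).
\]
By \eqref{eq:energy}, the integrand vanishes outside a set $\{E(\Sigma_0,\cdot)\leq T'\}$ that is independent of $t$, and this set has finite volume. By \eqref{eq:variation}, $|\partial_tE(\Sigma_t,\rho)|\leq CE(\Sigma_t,\rho)$, so the $t$-derivative of the integrand is bounded. We may therefore differentiate under the integral:
\[
I'(t)=\int_\chi F'\big(E(\Sigma_t,\rho)\big)\;d_{\Sigma_t}E(\cdot,\rho)(\dot\Sigma_t)\,d\mu(\rho).
\]
By Lemma \ref{lem:turn}, the change of variables $\rho\mapsto R_{\Sigma_t}\rho$ gives $I'(t)=-I'(t)$. So $I$ is constant. As $F$ is arbitrary, the push-forward of $\mu$ by $E(\Sigma,\cdot)$ is a Radon measure on $\R$ that does not depend on $\Sigma$.
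\end{proof}

\section{The Hopf decomposition}\label{sec:hopf}

In this section we prove Theorem \ref{thm:hopf}. For a Borel set $W\subset\chi$, we count the visits of an orbit to $W$ by
\[
N_W(\rho)=\#\{\Phi\in\Mod\mid\Phi.\rho\in W\}.
\]
This is a $\Mod$-invariant Borel function. The set $\PP=\PP(\Gamma,G)$ is invariant, and it is Borel because $E$ is continuous.

\begin{Lemma}\label{lem:unfolding}
If $N_W\leq N$ everywhere, then for all $T\geq0$,
\[
\int_W\nu\big(\T_\rho(T)\big)\,d\mu(\rho)\leq N\,\nu(\mathcal D)\,V(T)<\infty.
\]
\end{Lemma}

\begin{proof}
The translates of $\mathcal D$ cover $\T$. Using the invariance of $\nu$, and then that of $E$ and $\mu$ with the substitution $\rho=\Phi.\rho'$, we get
\begin{align*}
\int_W\nu\big(\T_\rho(T)\big)\,d\mu(\rho)
&\leq\sum_{\Phi}\int_{\mathcal D}\int_\chi\mathbf 1_W(\rho)\,\mathbf 1_{\{E(\Phi.\Sigma,\rho)\leq T\}}\,d\mu(\rho)\,d\nu(\Sigma)\\
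&=\int_{\mathcal D}\int_\chi N_W(\rho')\,\mathbf 1_{\{E(\Sigma,\rho')\leq T\}}\,d\mu(\rho')\,d\nu(\Sigma).
\end{align*}
By Proposition \ref{prop:distribution}, the inner integral is at most $NV(T)$ for every $\Sigma$.
\end{proof}

\begin{Lemma}\label{lem:volume-proper}
If $\nu(\T_\rho(T))$ is finite for every integer $T$, then $\rho$ has proper energy.
\end{Lemma}

\begin{proof}
Suppose that some $\T_\rho(T)$ is unbounded. Then it contains the centers of infinitely many disjoint unit balls. By \eqref{eq:energy}, these balls lie in $\T_\rho(e^2T)$, which therefore has infinite measure by Theorem \ref{thm:mcmullen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
Fix $\Sigma_0\in\T$ and let $\rho\in\PP$. Since $\Mod$ acts properly on $\T$, we have
\[
E(\Sigma_0,\Phi.\rho)=E(\Phi^{-1}.\Sigma_0,\rho)\longrightarrow\infty\qquad\text{as }\Phi\to\infty.
\]
So $\Phi.\rho$ leaves every compact set, and the stabilizer of $\rho$ is finite. Moreover, $E(\Sigma_0,\cdot)$ attains its minimum on the orbit of $\rho$, at finitely many points. Selecting the first of them for a fixed Borel total order on $\chi$ gives a Borel set meeting each orbit in $\PP$ once. The action on $\PP$ is thus dissipative.

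Now let $W\subset\chi\setminus\PP$ be a Borel set, and for each integer $N$ let $W_N=\{\rho\in W\mid N_W(\rho)\leq N\}$. Since $N_W$ is invariant, $N_{W_N}\leq N$ everywhere. By Lemmas \ref{lem:unfolding} and \ref{lem:volume-proper}, almost every point of $W_N$ belongs to $\PP$. Hence $\mu(W_N)=0$ for all $N$, that is, $N_W=\infty$ almost everywhere on $W$. The action on $\chi\setminus\PP$ is thus conservative. Taking $W=U\setminus\PP$, with $U$ in a countable basis of open sets, shows that almost every point outside $\PP$ is recurrent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:domain}]
A domain of discontinuity contains no recurrent point, so almost all of its points have proper energy. For these, $E(\cdot,\rho)$ has a minimum. By \eqref{eq:variation}, the harmonic map at a minimum is weakly conformal. It is not constant, since the energy would otherwise vanish identically. So it is a branched minimal immersion.
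\end{proof}

\section{Bowditch representations in $\CAT(-1)$ spaces}\label{sec:bowditch}

Our aim here is Theorem \ref{thm:equivalence}. Throughout, $\X$ is a complete $\CAT(-1)$ space, $\rho:\Gamma\to\Isom(\X)$ is a representation, and $|df|$ is the pointwise Lipschitz constant. The implications \ref{BQc} $\implies$ \ref{BQb} $\implies$ \ref{BQa} are immediate. We prove \ref{BQa} $\implies$ \ref{BQd} in Lemma \ref{lem:a-d} and \ref{BQd} $\implies$ \ref{BQc} in Proposition \ref{prop:d-c}.

\subsection{Energy and simple curves}
The first lemma is the argument of Schoen--Yau and Sacks--Uhlenbeck, as used in \cite{GW,Lab}. It only involves simple curves.

\begin{Lemma}\label{lem:a-d}
If $\rho$ satisfies \ref{BQa}, then it has proper energy.
\end{Lemma}

\begin{proof}
Let $\Sigma\in\T_\rho(T)$. If $\Sigma$ contains an annulus of modulus $M$ with core $\gamma$, the Cauchy--Schwarz inequality on each of its circles gives $M\,l_\rho(\gamma)^2\leq T$. By the collar lemma, a simple geodesic of hyperbolic length at most $\ell$ is the core of an annulus of modulus $M(\ell)>0$, and $M(\ell)\to\infty$ as $\ell\to0$.

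Condition \ref{BQa} bounds $l_\rho$ below on simple curves, so the systole of $\Sigma$ is bounded below. By Mumford's criterion, $\Sigma=\Phi.\Sigma'$ with $\Sigma'$ in a fixed compact set. Fix simple curves $\gamma_1,\dots,\gamma_k$ filling $S$. The curves $\Phi(\gamma_i)$ have bounded length on $\Sigma$, so the numbers $l_\rho(\Phi(\gamma_i))$ are bounded. By \ref{BQa}, there are finitely many possibilities for these curves, and hence for $\Phi$. So $\T_\rho(T)$ is bounded.
\end{proof}

Every simple curve is an edge of a triangulation of $S$ with one vertex. Such a triangulation has $4g-2$ triangles, and all its edges are simple curves.

\begin{Lemma}\label{lem:hyperbolic}
If $\rho$ has proper energy, then every simple curve has hyperbolic image.
\end{Lemma}

\begin{proof}
Assume that $l_\rho(\gamma)=0$, and let $c$ be the path given by \ref{F2} for $\rho(\gamma)$. Take a one-vertex triangulation having the closed geodesic $\gamma$ as an edge. Send a lift of the vertex on the axis of $\gamma$ to $c(0)$, send the edges to geodesic segments at constant speed, and cone off the triangles. This defines an equivariant Lipschitz map $f$.

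Let $\Sigma_M$ be obtained from $(S,h_0)$ by cutting along $\gamma$ and inserting the cylinder $[0,2M]\times\R/\Z$. Put $m(s)=1+\min\{s,2M-s\}$ and $t(s)=\log m(s)$. Extend $f$ equivariantly by sending $(s,u)\in[0,2M]\times[0,1]$ to the point at fraction $u$ of the segment from $c(t(s))$ to $\rho(\gamma)c(t(s))$. By convexity of the distance,
\[
|df|\leq|t'(s)|+Ce^{-t(s)}=\frac{1+C}{m(s)}
\]
almost everywhere on the cylinder. So $E(\Sigma_M,\rho)$ is bounded independently of $M$. But $\Sigma_M$ leaves every compact set as $M\to\infty$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:bounded}
Assume that every simple curve has hyperbolic image, and let $a,b\in\Gamma$ be the standard generators of a handle of $S$. For each $R$, the set of points of $\X$ moved at most $R$ by both $\rho(a)$ and $\rho(b)$ is bounded.
\end{Lemma}

\begin{proof}
Otherwise, by \ref{F1}, the axes of $\rho(a)$ and $\rho(b)$ have a common endpoint. Then $l_\rho([a,b])=0$ by \ref{F3}. This is impossible, because $[a,b]$ is a simple curve.
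\end{proof}

\subsection{Cone surfaces}
We next realize a given simple curve on a surface of bounded energy. This is a variant of the simplicial hyperbolic surfaces of Thurston and Bonahon \cite{Bon}; for $\CAT(-1)$ targets, compare \cite{MB}. The factor $2$ and the parameter $\varepsilon$ below serve to avoid degenerate triangles.

\begin{Lemma}\label{lem:cone}
Assume that every simple curve has hyperbolic image, and let $\gamma$ be a simple curve. There exist
\begin{itemize}
\item a hyperbolic metric $\sigma$ on $S$ with one cone point, of angle greater than $2\pi$,
\item a $\rho$-equivariant $2$-Lipschitz map $f:(\widetilde S,\sigma)\to\X$,
\item a $\gamma$-invariant path $L:\R\to\widetilde S$, parametrized by $\sigma$-length,
\end{itemize}
such that $d\big(f(L(s)),f(L(t))\big)\geq|s-t|-1$ for all $s,t\in\R$. The conformal structure $\Sigma_\gamma$ of $\sigma$ satisfies
\[
E(\Sigma_\gamma,\rho)\leq4\,\mathrm{Area}(\sigma)\leq16\pi(g-1).
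\]
\end{Lemma}

\begin{proof}
Take a one-vertex triangulation with $\gamma$ as an edge, and identify the vertices of its lift with $\Gamma$. Choose $x$ on the axis of $\rho(\gamma)$ and send the vertex $\alpha$ to $\rho(\alpha)x$. Each edge $e$ receives a length $\ell_e$, which is positive because $e$ is a simple curve.

Consider the $4g-2$ triangles in $\HH^2$ with side lengths $\ell_e$, which may be degenerate. Their angles are at least the corresponding Alexandrov angles in $\X$. Two of the edges at $x$ follow the axis of $\rho(\gamma)$ in opposite directions. They split the cycle of corners at $x$ into two chains, each of total angle at least $\pi$. So the angles of the triangles add up to at least $2\pi$, and their total area is at most $(4g-4)\pi$.

Halving all side lengths strictly decreases the area of a non-degenerate triangle and keeps a degenerate one degenerate. The total area thus becomes smaller than $(4g-4)\pi$. By continuity, this remains true for the side lengths $(\ell_e+\varepsilon)/2$, for some $0<\varepsilon\leq\min\{1,l_\rho(\gamma)\}$. These last triangles are non-degenerate. Gluing them gives a metric $\sigma$ with cone angle $(4g-2)\pi-\mathrm{Area}(\sigma)>2\pi$.

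For each $\alpha\in\Gamma$, attach to $\X$ a segment of length $\varepsilon/2$ at $\rho(\alpha)x$, and then divide all distances by $2$. The result is a $\CAT(-1)$ space with an action of $\Gamma$. The free ends of the new segments span triangles with side lengths $(\ell_e+\varepsilon)/2$. By \ref{F5}, there is an equivariant $1$-Lipschitz map from $(\widetilde S,\sigma)$ to this space which is isometric on edges. Collapsing the new segments gives $f$.

Let $L$ be the $\gamma$-invariant lift of the edge $\gamma$. The path $f\circ L$ runs monotonically along the axis of $\rho(\gamma)$ at speed $2$, with a pause of duration $\varepsilon/2$ at each vertex. Its mean speed is $2l_\rho(\gamma)/(l_\rho(\gamma)+\varepsilon)\geq1$. On any interval, it falls behind uniform motion at that speed by at most $\varepsilon\leq1$. This gives the required inequality. The energy bound follows from $|df|\leq 2$ and the conformal invariance of the energy.
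\end{proof}

\subsection{From proper energy to simple-stability}

\begin{Proposition}\label{prop:d-c}
If $\rho$ has proper energy, then it is simple-stable.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:hyperbolic}, we may apply Lemma \ref{lem:cone} to any simple curve $\gamma$. All constants below are independent of $\gamma$.

The surfaces $\Sigma_\gamma$ lie in a compact subset of $\T$. After an isotopy, we may thus assume that the smooth hyperbolic metric $h$ conformal to $\sigma$ belongs to a fixed compact family of metrics. The minimum $E_0$ of $E(\cdot,\rho)$ is positive, since otherwise the energy would vanish identically by \eqref{eq:energy}. Hence $\mathrm{Area}(\sigma)\geq E_0/4$.

Let us compare $\sigma$ with $h$. Write $\sigma=e^{2u}h$, let $p$ be the cone point and let $2\pi(1+\beta)$ be its angle, so that $0<\beta<2g-2$. Then
\[
\Delta_hu=e^{2u}-1+2\pi\beta\,\delta_p .
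\]
Since $u\to-\infty$ at $p$, the maximum principle gives $u\leq0$. Let $\mathcal G$ be the Green function of $h$ with mean zero. The difference $\mathcal G(y,y')-\frac1{2\pi}\log d_h(y,y')$ is uniformly bounded. If $\bar u$ denotes the mean of $u$, then
\[
u(y)=\bar u+\int_S\mathcal G(y,y')\,e^{2u(y')}\,dA_h(y')+2\pi\beta\,\mathcal G(y,p).
\]
The integral is uniformly bounded because $e^{2u}\leq1$. So $u\leq\bar u+C$, and the lower bound on $\mathrm{Area}(\sigma)=\int e^{2u}\,dA_h$ gives a lower bound on $\bar u$. Let $4r$ be a uniform lower bound for the injectivity radius of $h$. The same formula now shows that $u\geq-C'$ outside the $h$-disc of radius $r$ about $p$. The lifts of this disc have diameter $2r$ and are at least $6r$ apart. So a path joining two points at $h$-distance $D$ has $h$-length at least $\frac34(D-2r)$ outside them. Therefore the identity $(\widetilde S,d_0)\to(\widetilde S,\sigma)$ is uniformly Lipschitz and is a uniform quasi-isometry.

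It follows that $f$ is uniformly Lipschitz for $d_0$. By Lemma \ref{lem:bounded}, $f$ sends a basepoint of $\widetilde S$ into a fixed bounded set. By equivariance, $f$ is at uniformly bounded distance from $f_0$.

Since $f$ is $2$-Lipschitz for $\sigma$, the inequality of Lemma \ref{lem:cone} shows that $L$ is a uniform quasi-geodesic for $\sigma$, and hence for $d_0$. By the Morse lemma, any two points $y,y'$ on the $h_0$-axis of $\gamma$ are uniformly close to points $L(s),L(t)$. Then $d_0(y,y')\leq C''(|s-t|+1)$ and $d(f_0(y),f_0(y'))\geq|s-t|-C''$. This proves simple-stability, and completes the proof of Theorem \ref{thm:equivalence}.
\end{proof}

\section{Dynamics in rank one}\label{sec:rankone}

In this section $G$ is simple of real rank one, and the metric on $\X$ is scaled so that the maximum of the sectional curvature is $-1$.

\subsection{The Bowditch set and its complement}

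\begin{proof}[Proof of Theorem \ref{thm:rankone}]
By Theorem \ref{thm:equivalence}, $\mathrm{BQ}(\Gamma,G)=\PP(\Gamma,G)$. So (a) follows from Theorem \ref{thm:hopf}, and the second half of (b) from Corollary \ref{cor:domain}.

For the first half of (b) we recall the argument of \cite{Min}. By the local-to-global principle, simple-stability is an open condition with locally uniform constants. So on a compact set $\mathcal K\subset\mathrm{BQ}(\Gamma,G)$ we have $\frac1C\Vert\gamma\Vert\leq l_\rho(\gamma)\leq C\Vert\gamma\Vert$ for all simple curves $\gamma$. If $\Phi.\mathcal K$ meets $\mathcal K$, then $\Vert\Phi(\gamma)\Vert\leq C^2\Vert\gamma\Vert$ for all simple curves. Only finitely many $\Phi$ have this property.

For (c), let $W$ be a Borel set meeting each orbit in $\mathrm{BQ}(\Gamma,G)$ once. Stabilizers are finite, and finite subgroups of $\Mod$ have order at most $84(g-1)$, so $N_W\leq84(g-1)$. Put $T_0=32\pi(g-1)$, which is the bound of Lemma \ref{lem:cone} for the Hilbert--Schmidt norm. For every $\rho\in W$ the set $\T_\rho(T_0)$ is non-empty, so $\T_\rho(e^2T_0)$ contains a unit ball. Lemma \ref{lem:unfolding} gives
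\[
v_0\,\mu(W)\leq84(g-1)\,\nu(\mathcal D)\,V(e^2T_0)<\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonliftable}]
It suffices to show that every Bowditch representation $\rho$ in $\chi(\Gamma,\PSL(2,\C))$ lifts. The Bowditch set is open, liftability is locally constant, and faithful representations are dense \cite{DK}. So we may assume that $\rho$ is faithful and preserves no plane of $\HH^3$. It is then Zariski dense in $\PSL(2,\C)$, viewed as a real group.

Let $f:\widetilde S\to\HH^3$ be the branched minimal immersion at a minimum of the energy. The area of any equivariant map is approximated by half its energy in suitable conformal structures, so $f$ has least area among equivariant maps. By the theorem of Osserman and Gulliver \cite{Oss,Gul}, a least area disc in a $3$-manifold has no true interior branch point. So near each point, $f$ is the composition of some $z\mapsto z^k$ with an embedding.

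We show that $k=1$, following the method of \cite{GOR}. The oriented germs of these embedded surfaces form a connected real-analytic surface $N$ immersed in $\HH^3$. The group $\Gamma$ acts isometrically and cocompactly on $N$, and $f$ factors through an equivariant branched map $q:\widetilde S\to N$. Suppose that the action on $N$ is not proper. Then there are non-trivial elements $\alpha_n$ that move a given point of $N$ by a distance tending to $0$, with $\rho(\alpha_n)\to1$. A limit of the normalized logarithms of the $\rho(\alpha_n)$ is a non-zero Killing field tangent to an open subset of $N$, and hence to all of $N$. But the Killing fields tangent to $N$ form a proper $\Ad\rho$-invariant subspace, which is zero by Zariski density.

So the action on $N$ is proper, and it is free because $\Gamma$ is torsion-free. The fundamental group of the closed oriented surface $N/\Gamma$ surjects onto $\Gamma$, so its genus is at least $g$. By the Riemann--Hurwitz formula, the branched covering $S\to N/\Gamma$ induced by $q$ has no branch point.

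Thus $f$ is an immersion. The $\mathrm{SO}(3)$-bundle underlying $\rho$ is therefore $TS\oplus\R$. Its second Stiefel--Whitney class vanishes, so $\rho$ lifts.
\end{proof}

\subsection{An open set with a single elliptic curve}
We now prove Theorem \ref{thm:nonergodic}. Let $G=\PU(2,1)$, defined by the form $|z_1|^2+|z_2|^2-|z_0|^2$, and let $\zeta=e^{2i\pi/3}$. For $i=1,2$, let $P_i\subset\X$ be the complex line spanned by $e_i$ and $e_0$. These two lines have curvature $-4$ and meet orthogonally at $x=[e_0]$.

Cut $S$ along a separating simple curve $c$ into surfaces $S_1,S_2$ of genera $g_1,g_2\geq2$, so that $\Gamma=\Gamma_1*_{\langle c\rangle}\Gamma_2$. Let $O_i$ be the cone surface of genus $g_i$ and curvature $-4$ glued from a regular $4g_i$-gon with angle sum $2\pi/3$. We identify the complement of its cone point with the interior of $S_i$. The polygon tiles the plane, and its side length $\ell_i$ satisfies
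\[
\cosh\ell_i=\frac{\cos(\pi/4g_i)}{\sin(\pi/12g_i)}>7 .
\]
So every geodesic arc of $O_i$ from the cone point to itself has length at least $\ell_i>2.6$.

Lift the holonomy of $O_i$ to a representation of the free group $\Gamma_i$ into the copy of $\mathrm{SU}(1,1)$ acting on $\langle e_i,e_0\rangle$, in such a way that $c$ fixes $x$. The image of $c$ is a product of commutators, so it does not depend on the lift. If the angle sum $\theta$ of the polygon is allowed to vary, this image varies continuously, and it is the identity at $\theta=2\pi$ because Fuchsian surface groups lift. So its eigenvalues are $e^{\pm i(2\pi-\theta)/2}$, that is, $\zeta$ and $\zeta^2$ for $\theta=2\pi/3$. After replacing each representation by its complex conjugate if needed, the two images of $c$ in the coordinates $(z_1,z_2,z_0)$ are
\[
\mathrm{diag}(\zeta^2,1,\zeta)\qquad\text{and}\qquad\mathrm{diag}(1,\zeta,\zeta^2).
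\]
They agree in $\PU(2,1)$, so we obtain a representation $\rho_0:\Gamma\to G$. It fixes no point at infinity. Its centralizer fixes $P_1$ and $P_2$ pointwise, so $\rho_0$ is irreducible. The element $\rho_0(c)$ is elliptic with distinct eigenvalues, and this persists under small deformations. It rotates $P_1$ by $\zeta$ and $P_2$ by $\zeta^2$, so its centralizer preserves each $P_i$.

\begin{Lemma}\label{lem:one-elliptic}
For $\rho$ close to $\rho_0$, every simple curve $\gamma\neq c$ has hyperbolic image.
\end{Lemma}

\begin{proof}
Call a path in $\X$ a \emph{staircase} if it is piecewise geodesic, its corners are right angles, and consecutive corners are at least $2.6$ apart. At a corner $x_n$, the law of cosines gives $(x_{n-1}|x_{n+1})_{x_n}\leq\frac12\log2$. Since $2.6>3\log2$, an induction using \ref{F4} gives $(x_0|x_{n+1})_{x_n}\leq\frac32\log2$ for all $n$. Each corner therefore shortens distances by at most $3\log2$, and staircases are uniform quasi-geodesics.

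Put $\gamma$ in minimal position with respect to $c$. Since the cone angle is less than $\pi$, each arc of $\gamma\cap S_i$ is represented in $O_i$ by a simple geodesic from the cone point to itself that avoids this point in its interior. If $\gamma\subset S_i$, it is represented by a simple closed geodesic avoiding the cone point. See \cite{TWZ06} for both facts. A non-radial geodesic passing very close to a cone point of angle less than $\pi$ crosses itself. So there is a uniform $r>0$ such that these geodesics meet the ball of radius $r$ about the cone point only in their initial and final radial segments. We now identify $S_i$ with the complement of this ball.

Deform the developing maps $\widetilde S_i\to P_i$ into $\rho$-equivariant maps that depend continuously on $\rho$. Send each radial segment to the geodesic ending at the fixed point of the corresponding conjugate of $\rho(c)$. The lifted arcs of $\gamma$ then concatenate into a $\rho(\gamma)$-invariant path $p_{\rho,\gamma}$ in $\X$, which we parametrize by length in the $O_i$.

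Fix $\Lambda>0$, a sequence $\rho_n\to\rho_0$, and subpaths of length $\Lambda$ of paths $p_{\rho_n,\gamma_n}$. We claim that, up to isometries and a subsequence, they converge uniformly to a staircase. Each subpath has a bounded number of passages through cone points. Each piece between these passages is moved by $\Gamma$ into a fixed compact part of some $\widetilde S_i$, together with its radial segments. So it converges to a geodesic segment. At a passage, after translating by $\Gamma$, the two adjacent pieces are images under powers of $\rho_n(c)$ of paths converging to segments of $P_1$ and $P_2$ issued from $x$. These powers fix points converging to $x$, so they subconverge to elements of the centralizer of $\rho_0(c)$, which preserve $P_1$ and $P_2$. The limiting corner is thus a right angle, and the claim follows.

So for $\rho$ close enough to $\rho_0$, every subpath of length $\Lambda$ of every $p_{\rho,\gamma}$ is within distance $1$ of a staircase. For $\Lambda$ large, the local-to-global principle shows that $p_{\rho,\gamma}$ is a quasi-geodesic. Hence $\rho(\gamma)$ is hyperbolic.
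\end{proof}

\begin{Lemma}\label{lem:nonconstant}
The conjugacy class of $\rho(c)$ is not constant on any neighborhood of $\rho_0$.
\end{Lemma}

\begin{proof}
Let $\mathfrak z_i(\rho)\subset\mathfrak g$ be the centralizer of $\rho(\Gamma_i)$. It has dimension $1$ at $\rho_0$, hence dimension at most $1$ nearby. We first show that $\mathfrak z_1(\rho)=0$ for some $\rho$ arbitrarily close to $\rho_0$.

Let $Z$ span $\mathfrak z_1(\rho_0)$, and let $\mathfrak m$ be the image of $\ad Z$. It is a direct summand of the $\Gamma_1$-module $\mathfrak g$, on which $\ad Z$ is invertible and $c$ has no non-zero fixed vector. Since $\Gamma_1$ is free of rank at least $2$, there is a cocycle $u:\Gamma_1\to\mathfrak m$ that is not a coboundary. After subtracting a coboundary we have $u(c)=0$, so $u$ extends to a cocycle of $\Gamma$ vanishing on $\Gamma_2$. It is tangent to a smooth path $\rho_t$, because $\rho_0$ is irreducible. If $\mathfrak z_1(\rho_t)$ had dimension $1$ for all small $t$, it would have a smooth generator $Z_t$ with $Z_0=Z$. Differentiating $\Ad\rho_t(\alpha)Z_t=Z_t$ would give
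\[
[Z,u(\alpha)]=\Ad\rho_0(\alpha)\dot Z-\dot Z\qquad\text{for all }\alpha\in\Gamma_1 .
\]
Projecting to $\mathfrak m$ and inverting $\ad Z$ would show that $u|_{\Gamma_1}$ is a coboundary, a contradiction.

Now take $\rho$ close to $\rho_0$ with $\mathfrak z_1(\rho)=0$. The centralizer of $\rho(c)$ in $\mathfrak g$ has dimension $2$, so it contains some $Y\notin\mathfrak z_2(\rho)$. Consider the twist cocycle equal to $0$ on $\Gamma_1$ and to $\alpha\mapsto Y-\Ad\rho(\alpha)Y$ on $\Gamma_2$. It is non-zero, and it is not a coboundary because $\mathfrak z_1(\rho)=0$. Since $\rho(c)$ is regular, there is a conjugation-invariant function $F$, defined near $\rho(c)$, whose gradient there is $Y$. By Goldman's formula \cite{Gol86}, the twist cocycle is, up to sign, the Hamiltonian vector of the function $\rho\mapsto F(\rho(c))$. So this function has non-zero differential at $\rho$.
\end{proof}

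\begin{proof}[Proof of Theorem \ref{thm:nonergodic}]
Let $U\subset\chi(\Gamma,G)$ be a small connected neighborhood of $\rho_0$, and let $\mathcal U=\Mod.U$. By Lemma \ref{lem:one-elliptic}, each $\rho\in\mathcal U$ has exactly one non-hyperbolic simple curve $c_\rho$. In particular, $\mathcal U$ is disjoint from $\mathrm{BQ}(\Gamma,G)$. The conjugacy class of $\rho(c_\rho)$, taken up to inversion, is a continuous $\Mod$-invariant function on $\mathcal U$. On $U$ it is given by two real-analytic rotation angles, which are not both constant by Lemma \ref{lem:nonconstant}. So its level sets in $\mathcal U$ have measure zero. Since this function is almost everywhere constant on an ergodic component, no ergodic component has positive measure.
\end{proof}

\end{document}
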